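\documentclass[12pt]{article}
\usepackage[letterpaper,margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\newcommand{\St}{\tilde{\Sigma}}
\newcommand{\Ot}{\tilde{\mathcal O}}
\newcommand{\Oh}{\mathcal O}
\newcommand{\T}{^{\mathrm T}}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\tr}{Tr}

\title{\bf Iterative Methods for Mat\'ern Gaussian Processes without the Curse of Dimensionality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Inference for Gaussian processes rests on linear solves with a dense covariance matrix. Existing guarantees for fast solvers deteriorate exponentially with the input dimension, or they require that few eigenvalues be large. We show that neither restriction is needed for Mat\'ern covariances. For every smoothness $\nu>0$ and any $n$ locations in $\mathbb R^d$, we construct a multilevel preconditioner whose average condition number is polylogarithmic in $n$ and the inverse nugget, and independent of $d$, the range and the design. Given the distances, the exact system is then solved to high precision in $\Ot(n^2d^{\lceil\nu\rceil-1})$ operations, and in $\Ot(n^2)$ for each further right-hand side. Stochastic estimates of likelihoods, gradients and predictive variances follow. For $\nu\le1$, which includes the exponential covariance, a solve costs only polylogarithmically many matrix-vector products, so that fast summation implies fast kriging in every dimension. For $\nu>1$, removing $d$ from the cost would give a nearly quadratic solver for general positive definite systems.
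\end{abstract}

\section{Introduction}
A Gaussian process (GP) observed at $n$ locations has a dense $n\times n$ covariance matrix. A Cholesky decomposition takes $\Oh(n^3)$ operations. Fast matrix multiplication lowers this to $n^{\omega+o(1)}$, where $\omega\le9/4$ according to \citet{openai}. Iterative methods replace the decomposition by matrix-vector products \citep{gardner}, and their cost is decided by the preconditioner. \citet{gyger} develop such methods for the full-scale approximation of \citet{sang}, which adds a tapered residual to a low-rank term. Their preconditioner needs few iterations in experiments, but their bound on the number of iterations grows polynomially in $n$ and the inverse nugget. This raises a basic question. Can the exact model be solved at roughly the cost of multiplying by its covariance matrix, whatever the locations and parameters?

Two lines of work give partial answers. The first uses geometry. It includes hierarchical matrices \citep{ambikasaran,angleitner}, multiresolution approximations \citep{katzfuss} and sparse Cholesky factors. \citet{sso} and \citet{sko} prove nearly linear cost for Green's functions of elliptic operators at homogeneous designs, with factors such as $\log^{2d}n$. Bounds of this kind say nothing once $d$ is of order $\log n$. The second line uses the spectrum \citep{avron,dmy}. Its strongest result, due to \citet{ds}, solves a positive definite system in $\Ot(n^2+k^\omega)$ operations if all but $k$ eigenvalues are, on average, comparable to the smallest. This covers a nugget of constant size. For a small nugget, however, $k$ can be of order $n$, for instance when well-separated locations each have a close twin. Preconditioners that combine low-rank and sparse factors also apply in high dimensions \citep{kaminetz}, but we know of no worst-case guarantee for them. To our knowledge, nothing better than $n^{\omega+o(1)}$ was known for any Mat\'ern covariance at arbitrary locations when $d\ge\log n$ and the nugget is polynomially small.

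In this article, we remove both restrictions. We build a preconditioner with polylogarithmic average condition number in every dimension (Theorem~\ref{thm:prec}) and obtain a nearly quadratic solver (Theorem~\ref{thm:solve}). For $\nu\le2$, which includes the Mat\'ern-$3/2$ covariance, the total cost is $\Ot(n^2d)$. Up to logarithms, this is the cost of filling in the matrix entry by entry. For $\nu\le1$, we answer the question above in full: solving is as cheap as multiplying, however fast multiplication may be (Theorem~\ref{thm:mv}).

The proofs rest on two dimension-free facts. The short-range part of the covariance has a localized inverse at any design, which we show by the method of \citet{combes}. In addition, a trace inequality for tapered matrices compares different scales without counting neighbors or volumes. It extends an inequality of \citet{vybiral}. We also use shifted grids \citep{hochbaum}, balancing domain decomposition \citep{mandel}, and randomized Gauss--Seidel iterations \citep{leventhal,griebel}. Passing local polynomial information between scales is familiar from Whitney extension \citep{fefferman}, where the constants depend heavily on $d$.

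Section~\ref{sec:model} introduces the model. Section~\ref{sec:iter} presents the preconditioner and its convergence theory, and Section~\ref{sec:rough} treats rough covariances. All proofs are in the appendices.

\section{Gaussian process models in any dimension}\label{sec:model}
We observe $Y\sim\mathcal N(0,\St)$ at locations $\mathcal S=\{s_1,\dots,s_n\}$ in $\mathbb R^d$, where
\[
\St=\Sigma+D,\qquad \Sigma_{ss'}=c(\|s-s'\|),
\]
and $D$ is a diagonal matrix of nugget variances $D_s$. Locations may repeat. Marginal variances, ranges and geometric anisotropy are absorbed by rescaling $Y$ and the locations. A linear mean requires one further solve per covariate.

\begin{assumption}\label{as:kernel}
We have $c(r)=\int e^{-tr^2}\mu(dt)$ for a probability measure $\mu$ on $(0,\infty)$. For some $\nu>0$ and $C_0\ge1$, the tail $a(t)=\mu([t,\infty))$ satisfies $C_0^{-1}t^{-\nu}\le a(t)\le C_0t^{-\nu}$ for $t\ge1$.
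\end{assumption}
\begin{assumption}\label{as:U}
The number $U$ satisfies $U\ge n$ and $U^{-1}\le D_s\le U$ for all $s$, and it exceeds a sufficiently large constant.
\end{assumption}

For the Mat\'ern function $c(r)=2^{1-\nu}r^\nu K_\nu(r)/\Gamma(\nu)$, the variable $1/(4t)$ has a gamma distribution with shape $\nu$, so Assumption~\ref{as:kernel} holds. By Karamata's Tauberian theorem, it also holds for the powered exponential and generalized Cauchy functions $\exp(-r^{2\nu})$ and $(1+r^{2\nu})^{-\alpha}$ with $\nu<1$.

We write
\[
L=\log U,\qquad q=\lceil\nu\rceil,\qquad m=\binom{d+q-1}{q-1}=\Oh(d^{q-1}).
\]
Thus $m$ is the dimension of the space of polynomials of degree less than $q$. Constants, denoted by $C$ or hidden in $\Oh$, depend only on the function $c$, and $\Ot$ also hides a power of $L$ that depends only on $\nu$. Our accuracy and failure probability are both $1/U$. They can be improved at polylogarithmic cost by increasing $U$.

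\subsection{Decomposition into scales}
Let $G_t=[\exp(-t\|s-s'\|^2)]_{s,s'}$. For $\tau\ge0$, define the short-range covariance
\[
F_\tau=D+\int e^{-\tau/t}G_t\,\mu(dt)=D+\big[c_\tau(\|s-s'\|)\big]_{s,s'}.
\]
Then $F_0=\St$, the matrices decrease with $\tau$ in the Loewner order $\preceq$, and $U^{-1}I\preceq F_\tau\preceq2UI$. In the Mat\'ern case, $c_\tau(r)=(1+4\tau)^{-\nu}c(r\sqrt{1+4\tau})$ is again Mat\'ern. We count exact real operations, including elementary functions, random draws and evaluations of $c_\tau$.

For $\tau\ge1$, Assumption~\ref{as:kernel} gives
\begin{align}
c_\tau(0)&=\int_0^\infty e^{-x}a(\tau/x)\,dx\le C\tau^{-\nu},\label{eq:mass}\\
\int\min\{1,(t/\tau)^q\}\,\mu(dt)&=\tau^{-q}\int_0^\tau qt^{q-1}a(t)\,dt\le C(1+\log\tau)\,a(\tau).\label{eq:moment}
\end{align}
For $Q\subseteq\mathcal S$, we write $F_\tau|_Q$ for the principal submatrix. Matrices indexed by $Q$, including inverses, are padded with zeros when they appear in sums or traces.

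\section{Iterative methods for the exact model}\label{sec:iter}
\subsection{Parameter estimation and predictive variances}
The negative log-likelihood is $\frac12\log\det(2\pi\St)+\frac12y\T\St^{-1}y$. Like the predictive mean, its second term needs one solve. The remaining quantities can be estimated by standard simulation methods \citep{stein,gardner,gyger}. We record the reduction in the form we need.

\begin{proposition}\label{prop:inf}
Let $0<\eta<1$, and consider $n_p\le n$ prediction locations whose nuggets satisfy Assumption~\ref{as:U}. The following can be computed with $\Ot(\eta^{-2})$ solves and matrix-vector products:
\begin{enumerate}
\item[(a)] a draw from $\mathcal N(0,\St)$;
\item[(b)] an unbiased estimate of the negative log-likelihood with variance at most $\eta^2n$;
\item[(c)] an unbiased estimate of its gradient in a fixed number of parameters, with covariance at most $\eta^2$ times the Fisher information;
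\item[(d)] all predictive variances within a factor $1\pm\eta$, with probability at least $1-1/U$.
\end{enumerate}
The solves involve $\Ot(1)$ matrices of the form $\Sigma+D'$, on at most $2n$ locations, with $U$ replaced by a power of itself. The statements hold up to a numerical error of $1/U$ relative to the norms of the inputs.
\end{proposition}
See Appendix~\ref{app:inf} for the proof. The errors in (b) and (c) are of order $\eta$ times the sampling fluctuations of the log-likelihood and the score.

\subsection{Overlapping cells}\label{sec:cells}
We use functions $h_1,\dots,h_g:\mathcal S\to\mathbb R$, with $g\le CL^2$, such that
\begin{equation}\label{eq:embed}
\max_i|h_i(s)-h_i(s')|\le\|s-s'\|\le CL\max_i|h_i(s)-h_i(s')|.
\end{equation}
Distances to suitable random subsets have this property in any $n$-point metric space \citep[Section~15.7]{matousek}. They are found and verified in $\Oh(n^2L^2)$ expected operations. If coordinates are available, we may instead take $h_i(s)=z_i\T s/(4\sqrt L)$ for $\lceil10L\rceil$ independent standard normal vectors $z_i$. This costs $\Oh(ndL)$. A union bound over pairs gives \eqref{eq:embed} with probability at least $1-U^{-2}$.

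Set $N=\lceil20L^3\rceil$, $b=8Ng$, $\tau_0=0$, and for $j\ge1$
\[
\tau_j=b^{2(j-1)},\qquad \rho_j=120L^2/\sqrt{\tau_j},\qquad w_j=2\lceil gL\rceil\rho_j.
\]
Let $J$ be the first index with $\tau_J^\nu\ge U^3$. Then $J$ and $\log\tau_J$ are $\Oh(L)$, and \eqref{eq:mass} gives $D\preceq F_{\tau_J}\preceq2D$.

A \emph{grid} of level $j$ has independent shifts $u_1,\dots,u_g$, uniform on $[0,w_j)$. It discards $s$ if $(h_i(s)-u_i)\bmod w_j<\rho_j$ for some $i$. It groups the remaining locations into \emph{boxes} according to the vector $(\lfloor(h_i(s)-u_i)/w_j\rfloor)_i$. Distinct boxes are at least $\rho_j$ apart. Each has diameter at most $R_j=CLw_j$, and
\begin{equation}\label{eq:ratio}
1\le R_j^2\tau_j\le R_j^2\tau_{j+1}\le CL^{22}.
\end{equation}

We draw $N$ independent grids at each level $1,\dots,J$. The only \emph{cell} of level $0$ is the root $\mathcal S$. The \emph{children} of a cell $Q$ of level $j<J$ are its nonempty intersections with the boxes of the grids of level $j+1$. They are the cells of level $j+1$. Cells of level $J$ are called leaves. Equal cells of the same level are stored only once. A sum $\sum_{Q'}$ runs over the children of $Q$ grid by grid, with repetitions, so that $\sum_{Q'}|Q'|\le N|Q|$. For a cell of level $j$, we set $A_Q=F_{\tau_j}|_Q$.

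\subsection{Preconditioning}\label{sec:prec}
For $B\succeq0$, define the \emph{detrended} matrix $B^\perp$ by
\[
f\T B^\perp f=\min_P\,(f-P)\T B(f-P),
\]
where $P$ ranges over polynomials of degree less than $q$, evaluated at the locations. We have $0\preceq B^\perp\preceq B$ and $B^\perp P=0$, and the map $B\mapsto B^\perp$ is monotone. If $B'\succeq0$ annihilates these polynomials, then $(B+B')^\perp=B^\perp+B'$.

A \emph{sweep} for $A\succ0$ along a matrix $V$ is defined as follows. Draw $k$ columns $v_1,\dots,v_k$ of $V$ independently, with probabilities proportional to $v\T Av$, and keep them fixed. Given $y$, start from $x=0$ and apply
\[
x\gets x+v\,\frac{v\T y-(Av)\T x}{v\T Av}
\qquad\text{for }v=v_1,\dots,v_k,v_k,\dots,v_1.
\]
This defines a linear map $y\mapsto Xy$. In Algorithm~\ref{alg}, we use $\theta=(1-5/L)^{-1}$ and $\kappa=CL^{24q+2}$ with $C$ sufficiently large.

\begin{algorithm}[ht]
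\caption{Multilevel preconditioner}\label{alg}
\begin{algorithmic}[1]
\State For each leaf $Q$, set $H_Q\gets(D|_Q)^{-1}$ and $B_Q\gets0$
\For{$j=J-1,\dots,0$ and each cell $Q$ of level $j$}
\State $M_Q\gets\frac{\theta}{N}\sum_{Q'}(H_{Q'}+B_{Q'})$, in factored form $V_QV_Q\T$
\State $X_Q\gets$ sweep for $A_Q$ along $V_Q$ with $k=\lceil5\kappa L|Q|\rceil$
\State If $j\ge1$, set $H_Q\gets X_Q-X_Q^\perp$ and $B_Q\gets M_Q^\perp$
\EndFor
\State \Return $V=V_{\mathcal S}$ and $X=X_{\mathcal S}$
\end{algorithmic}
\end{algorithm}

If $X_Q$ were exactly $A_Q^{-1}$, then $f\T H_Qf$ would be the squared norm of the generalized least squares trend of $f$ in $Q$. The matrix $B_Q$ measures how much the trends of the children differ from a common trend, and it adds the same quantity for all finer levels. The preconditioner is therefore a multilevel analysis of variance. Appendix~\ref{app:main} specifies the factors $V_Q$.

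\subsection{Convergence theory}
\begin{theorem}\label{thm:prec}
\textbf{Dimension-free average condition number:}
Under Assumptions~\ref{as:kernel} and~\ref{as:U}, with probability at least $1-1/U$, Algorithm~\ref{alg} returns a matrix $V$ with
\[
\St^{-1}\preceq VV\T\qquad\text{and}\qquad\tr(V\T\St V)\le\kappa n,\qquad\kappa=\Oh(L^{24q+2}).
\]
In expectation, $V$ has $\Ot(n)$ columns, and a product with $V$ or $V\T$ costs $\Ot(nm)$ operations.
\end{theorem}
For the proof, see Appendix~\ref{app:main}. The eigenvalues of $VV\T\St$ are thus at least $1$, and their mean is at most $\kappa$. The dimension, the range and the spacing of the locations do not enter this bound.

\begin{theorem}\label{thm:solve}
\textbf{Linear solves in nearly quadratic time:}
Let Assumptions~\ref{as:kernel} and~\ref{as:U} hold, and let the locations and their distances be given. For $\nu\le1$, the distances alone suffice. Algorithm~\ref{alg} takes $\Oh(n^2mL^{24q+7})$ expected operations. With probability at least $1-1/U$, the operator $X$ is symmetric and satisfies
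\begin{equation}\label{eq:goal}
(1-1/U)\,\St^{-1}\preceq X\preceq\St^{-1}.
\end{equation}
A product with $X$ costs $\Oh(n^2L^{24q+3})$ operations.
\end{theorem}
For the proof, see Appendix~\ref{app:main}. By \eqref{eq:goal}, $Xy$ solves $\St x=y$ with relative error $1/U$ in the $\St$-norm. Fast matrix multiplication is not used. The cost is $n^{2+o(1)}$ whenever $d=n^{o(1)}$ and $U$ is polynomial in $n$. All tasks in Proposition~\ref{prop:inf} take $\Ot(n^2(d+m+\eta^{-2}))$ expected operations, once the derivatives of $\St$ are given.

Noise-free interpolation is covered as well. If the locations are at least $\delta$ apart, then $G_t\succeq I/2$ for $t\ge t_*=\max\{1,\delta^{-2}\log(2n)\}$, by diagonal dominance. Hence $\Sigma\succeq\frac12a(t_*)I$, and a nugget $\varepsilon a(t_*)/2$ changes $\Sigma^{-1}$ by a factor of at most $1+\varepsilon$. We then have $L=\Oh(\log(2n/(\varepsilon\min\{1,\delta\})))$.

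For $\nu\le1$, we have $m=1$, and the cost is nearly linear in the size of the distance matrix. The next result explains why this stops at $\nu=1$.

\begin{proposition}\label{prop:hard}
Fix a covariance function satisfying Assumption~\ref{as:kernel} with $\nu>1$. Suppose that an operator satisfying \eqref{eq:goal} can be constructed from the distances and applied in $\Ot(n^2)$ operations, in every dimension. Then every system $Bx=y$ with $U^{-1}I\preceq B\preceq I$ can be solved with relative error $\Oh(1/U)$ in $\Ot(n^2)$ operations.
\end{proposition}
For the proof, see Appendix~\ref{app:inf}. No such algorithm is known for general matrices $B$.

\section{The preconditioner for rough covariances}\label{sec:rough}
For $\nu\le1$, the trend in a cell is a constant, and it can be replaced by a single observation. The columns of the preconditioner then have at most two nonzero entries. This lets us dispense with the dense matrix.

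\begin{theorem}\label{thm:mv}
\textbf{Solving is as cheap as multiplying:}
Let Assumptions~\ref{as:kernel} and~\ref{as:U} hold with $\nu\le1$. From the coordinates of the locations, one can construct in $\Ot(nd)$ expected operations a symmetric operator $X$ that satisfies \eqref{eq:goal} with probability at least $1-1/U$. Applying $X$ requires only products with principal submatrices of $\St$, and $\Ot(n)$ further expected operations. The expected sum of the orders of these submatrices is $\Ot(n)$.
\end{theorem}
For the proof, see Appendix~\ref{app:mv}. If a product on $n'\le n$ locations costs at most $n'T$, with $T\ge1$, then a solve costs $\Ot(nT)$. Conversely, $\Sigma y=\lambda\{y-\lambda(\Sigma+\lambda I)^{-1}y\}+\Oh(n^2\|y\|/\lambda)$, so one accurate solve with a large nugget yields a product. The two problems therefore have the same complexity up to logarithms, in every dimension. The proof also applies if the products use a fixed symmetric matrix within a constant factor of $\St$ in the Loewner order, in which case $X$ inverts that matrix.

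\section{Conclusion}
We have shown that exact Mat\'ern systems can be solved in a number of operations that is nearly quadratic in $n$ and polynomial in $d$. The dependence on the nugget and the accuracy is polylogarithmic, and there is no condition on the design. For $\nu\le1$, solving reduces to multiplication.

These are complexity results. The powers of $L$ are large and have not been optimized. We have not analyzed rounding errors or run experiments, and log-determinants are obtained at Monte Carlo accuracy only. It remains open whether Theorem~\ref{thm:mv} extends to $\nu>1$ with a factor polynomial in $d$, and whether Theorem~\ref{thm:solve} has an analogue for the squared exponential covariance.

\appendix
\section{Localization}\label{app:loc}
We use the matrix Chernoff inequality \citep[Theorem~1.1 and Remark~5.3]{tropp}. If $Z_i$ are independent matrices of order $n'$ with $0\preceq Z_i\preceq I$ and $\sum_i\E Z_i\succeq\lambda I$, then for $0<\delta<1$
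\begin{equation}\label{eq:chernoff}
\mathbb P\Big(\lambda_{\min}\big(\textstyle\sum_iZ_i\big)<(1-\delta)\lambda\Big)\le n'e^{-\delta^2\lambda/2}.
\end{equation}

\begin{lemma}\label{lem:decay}
\textbf{Decay of the inverse.}
Let $S\subseteq\mathcal S$, $\tau>0$ and $A=F_\tau|_S$. If $\|s-s'\|\ge120L^2/\sqrt\tau$, then $|A_{ss'}|\le U^{-10}$ and $|(A^{-1})_{ss'}|\le U^{-10}$.
\end{lemma}
\begin{proof}
Put $t_0=\tau/(20L)$, and obtain $A_0$ from $A$ by deleting the contribution of $t<t_0$. The entries of $A-A_0$ are at most $U^{-20}$. Since $A,A_0\succeq U^{-1}I$, we get $\|A^{-1}-A_0^{-1}\|\le U^{-17}$. Also $|(A_0)_{ss'}|\le e^{-720L^3}$, which proves the first claim.

Let $\zeta$ have the direction of $s-s'$ and squared length $t_0/(4L)$, and let $Z=\operatorname{diag}(e^{\zeta\T x})_{x\in S}$. Fix $t\ge t_0$ and let $\xi\sim\mathcal N(0,2tI_d)$. Completing the square gives
\[
e^{\zeta\T h-t\|h\|^2}=e^{\|\zeta\|^2/(4t)}\,\E\,e^{\mathrm i\xi\T(h-\zeta/(2t))}.
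\]
For a real unit vector $v$, it follows that
\[
v\T ZG_tZ^{-1}v=e^{\|\zeta\|^2/(4t)}\,\E\Big[\Big|\sum_{x\in S}v_xe^{\mathrm i\xi\T x}\Big|^2\cos\frac{\xi\T\zeta}{2t}\Big].
\]
The prefactor is at most $2$, and the squared modulus is at most $U$. The argument of the cosine is centered normal with variance at most $1/(8L)$, so the cosine is negative with probability at most $2U^{-4}$. The expression is therefore at least $-4U^{-3}$.

Integrate over $t$ and note that $Z$ commutes with $D$. This gives $v\T ZA_0Z^{-1}v\ge1/(2U)$, and hence $\|ZA_0^{-1}Z^{-1}\|\le2U$. Thus
\[
|(A_0^{-1})_{ss'}|\le2Ue^{-\|\zeta\|\|s-s'\|}\le2Ue^{-13L}=2U^{-12}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cut}
\textbf{Cutting a cell.}
Assume \eqref{eq:embed}, and condition on the grids of levels at most $j<J$. For each cell $Q$ of level $j$, with probability at least $1-U^{-4}$,
\begin{equation}\label{eq:cut}
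(1-4/L)\,A_Q^{-1}\preceq\frac1N\sum_{Q'}A_{Q'}^{-1}.
\end{equation}
\end{lemma}
\begin{proof}
Write $F=F_{\tau_{j+1}}$, $\rho=\rho_{j+1}$, $k=\lceil gL\rceil$ and $w=2k\rho$. We first cut a fixed set $S$ along one function $h=h_i$ with shift $u$. For $0\le l<k$, let
\[
\Gamma_l=\{s\in S:(h(s)-u-2l\rho)\bmod w<\rho\},\qquad\Gamma=\textstyle\bigcup_l\Gamma_l.
\]
The sets $\Gamma_l$ have the same distribution and are at least $\rho$ apart. Put $\Omega=(F|_S)^{-1}\succeq I/(2U)$. Block inversion gives
\[
\Omega-(F|_{S\setminus\Gamma_l})^{-1}=\Omega\,(\Omega|_{\Gamma_l})^{-1}\,\Omega.
\]
By Lemma~\ref{lem:decay}, $\Omega|_\Gamma$ differs from its block diagonal part $\sum_l\Omega|_{\Gamma_l}$ by at most $U^{-9}$ in norm. It is therefore at most twice that part, and
\[
\sum_l\Omega\,(\Omega|_{\Gamma_l})^{-1}\,\Omega\preceq2\,\Omega\,(\Omega|_\Gamma)^{-1}\,\Omega\preceq2\Omega.
\]
Taking expectations yields $\E(F|_{S\setminus\Gamma_0})^{-1}\succeq(1-2/k)(F|_S)^{-1}$.

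Now start from $Q$ and apply this successively to $h_1,\dots,h_g$, whose shifts are independent. The set $S\subseteq Q$ retained by one grid satisfies
\[
\E(F|_S)^{-1}\succeq(1-2/k)^g(F|_Q)^{-1}\succeq(1-2/L)(F|_Q)^{-1}.
\]
Moreover, $0\preceq(F|_S)^{-1}\preceq(F|_Q)^{-1}$ always. Conjugate by $(F|_Q)^{1/2}$ and apply \eqref{eq:chernoff} to the $N$ grids, with $\delta=1/L$ and $\lambda=N(1-2/L)\ge10L^3$. With probability at least $1-U^{-4}$, the average of the $N$ matrices $(F|_S)^{-1}$ is at least $(1-3/L)(F|_Q)^{-1}$.

Finally, the children from one grid are at least $\rho$ apart. By Lemma~\ref{lem:decay}, the corresponding block diagonal part of $F|_S$ is at most $(1+U^{-8})F|_S$. Its inverse is the sum of $A_{Q'}^{-1}$ over these children. Since $F|_Q\preceq A_Q$, we obtain \eqref{eq:cut}.
\end{proof}

\begin{lemma}\label{lem:overlap}
\textbf{Number of cells.}
Let $\Delta(s)$ be the number of distinct cells, over all levels, that contain $s$. Then $\E\Delta(s)^2\le CJ^2N^2$.
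\end{lemma}
\begin{proof}
Fix $s$ and a level $j\ge1$. Call a grid of level $l<j$ critical if some $h_i(s)-u_i$ is within $w_j$ of $\{0,\rho_l\}+w_l\mathbb Z$. This has probability at most $4gb^{l-j}$, independently for different grids. These probabilities sum to at most $4Ng/(b-1)\le1$. The number $Z$ of critical grids therefore satisfies $\E4^Z\le e^3$.

A cell of level $j$ containing $s$ is an intersection of boxes containing $s$, one from each level up to $j$. A box from a noncritical grid contains the entire box of level $j$, so it can be omitted. The cell is thus determined by one grid of level $j$ and a set of critical grids. There are at most $N2^Z$ choices. Minkowski's inequality over the levels completes the proof.
\end{proof}

In particular, the expected number of cells is $\Oh(nL^4)$. By a union bound, \eqref{eq:cut} holds for all cells that are not leaves with probability at least $1-U^{-2}$.

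\section{Trace inequalities}\label{app:trace}
Let $\circ$ denote the entrywise product.

\begin{lemma}\label{lem:taper}
\textbf{Trace inequality for tapering.}
If $T$ is a correlation matrix and $B\succ0$, both of order $n'$, then $\tr\big(B\,(B\circ T\circ T)^{-1}\big)\le n'$. Consequently, for $S\subseteq\mathcal S$, $\tau\ge1$ and $0\le t\le\tau$,
\begin{equation}\label{eq:trace}
\tr\big((F_\tau|_S)^{-1}G_t\big)\le\frac{e\,|S|}{a(\tau)}.
\end{equation}
\end{lemma}
\begin{proof}
Let $K=B\circ T\succ0$. By the Schur product theorem,
\[
\begin{pmatrix}K&I\\I&K^{-1}\end{pmatrix}\circ\begin{pmatrix}T&T\\T&T\end{pmatrix}
=\begin{pmatrix}K\circ T&I\\I&K^{-1}\circ T\end{pmatrix}\succeq0.
\]
Hence $(K\circ T)^{-1}\preceq K^{-1}\circ T$, a special case of an inequality of \citet{choi}. Therefore
\[
\tr\big(B(K\circ T)^{-1}\big)\le\tr\big(B(K^{-1}\circ T)\big)=\tr\big((B\circ T)K^{-1}\big)=n'.
\]

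Restrict all matrices to $S$. For $u\ge\tau$, take $B=G_t+U^{-1}I$ and $T=G_{(u-t)/2}$. This gives $\tr(G_t(G_u+U^{-1}I)^{-1})\le|S|$. We also have
\[
F_\tau\succeq e^{-1}\int_{[\tau,\infty)}(G_u+U^{-1}I)\,\mu(du).
\]
Operator convexity of the inverse, applied with the probability measure $\mu/a(\tau)$ on $[\tau,\infty)$, proves \eqref{eq:trace}.
\end{proof}
When $B$ tends to the matrix of ones, the first claim becomes the inequality $T\circ T\succeq\mathbf 1\mathbf 1\T/n'$ of \citet{vybiral}.

For $0\le\tau'<\tau$, we split the integral defining $F_{\tau'}$ at $t=\tau$ to obtain
\begin{equation}\label{eq:split}
F_{\tau'}\preceq eF_\tau+\int_{t<\tau}e^{-\tau'/t}G_t\,\mu(dt).
\end{equation}

\begin{lemma}\label{lem:detrend}
\textbf{Variance of detrended contrasts.}
Assume \eqref{eq:embed}, and let $Q$ be a cell of level $1\le j<J$. Suppose that $0\preceq K\preceq\frac2N\sum_{Q'}A_{Q'}^{-1}$ and that $K$ annihilates all polynomials of degree less than $q$. Then $\tr(K\St)\le CL^{24q+1}|Q|$.
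\end{lemma}
\begin{proof}
Put $\tau=\tau_{j+1}$, $R=R_j$ and $\Lambda=2e|Q|/a(\tau)\ge1$. Define $\psi(x)=\tr(KG_{x/R^2})$. By \eqref{eq:trace},
\[
0\le\psi(x)\le\Lambda\qquad\text{for }0\le x\le R^2\tau,
\]
and this interval contains $[0,1]$.

The matrix $K$ is supported on $Q\times Q$ and has norm at most $2U$. The Taylor coefficients
\[
\psi_k=\frac{(-1)^k}{k!}\sum_{s,s'\in Q}K_{ss'}\,\frac{\|s-s'\|^{2k}}{R^{2k}}
\]
therefore satisfy $|\psi_k|\le2U^3/k!$. Each monomial of $\|s-s'\|^{2k}$ has degree at most $k$ in $s$ or in $s'$. Hence $\psi_k=0$ for $k<q$.

Let $\pi$ be the Taylor polynomial of $\psi$ of degree $k_0=\lceil4L\rceil+q$. On $[0,1]$, we have $|\psi(x)-\pi(x)|\le x^q$, and so $|\pi|\le2\Lambda$. Markov's inequality for polynomials, applied $q$ times, gives $|\pi^{(q)}|\le2\Lambda(2k_0^2)^q$ on $[0,1]$. Since $\pi$ vanishes to order $q$ at zero,
\[
\psi(x)\le C\Lambda(L^2x)^q\qquad\text{for }0\le x\le1.
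\]
The same bound holds for $1\le x\le R^2\tau$, because $\psi\le\Lambda$ there.

Finally, $\tr(KF_\tau)\le\frac2N\sum_{Q'}|Q'|\le2|Q|$. By \eqref{eq:split} with $\tau'=0$,
\[
\tr(K\St)\le2e|Q|+C\Lambda(L^2R^2\tau)^q\int_{t<\tau}(t/\tau)^q\,\mu(dt).
\]
The claim follows from \eqref{eq:moment} and \eqref{eq:ratio}.
\end{proof}

\section{Convergence analysis and runtime}\label{app:main}
The following is the usual analysis of randomized Gauss--Seidel iterations \citep{leventhal,griebel}, in symmetrized form.

\begin{lemma}\label{lem:sweep}
\textbf{Convergence of a sweep.}
Let $A\succ0$ have order $n'\le U$. A sweep is symmetric and satisfies $0\preceq X\preceq A^{-1}$. If $VV\T\succeq A^{-1}$ and $k\ge5L\tr(V\T AV)$, then $X\succeq(1-1/U)A^{-1}$ with probability at least $1-U^{-3}$. Given $V$ and $AV$, a product with $X$ costs $\Oh(kn')$ operations.
\end{lemma}
\begin{proof}
Let $z_i=A^{1/2}v_i/\|A^{1/2}v_i\|$ and $\Pi=(I-z_kz_k\T)\cdots(I-z_1z_1\T)$. An update multiplies the error $A^{1/2}(A^{-1}y-x)$ by $I-z_iz_i\T$. Thus
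\[
X=A^{-1/2}(I-\Pi\T\Pi)A^{-1/2}.
\]
With $T=\tr(V\T AV)$, we have $\E z_iz_i\T=A^{1/2}VV\T A^{1/2}/T\succeq I/T$. It follows that $\E\|\Pi\|_F^2\le n'(1-1/T)^k\le U^{-4}$. Hence $\|\Pi\|^2\le1/U$ with probability at least $1-U^{-3}$. Each update costs $\Oh(n')$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:prec} and~\ref{thm:solve}]
We use the verified functions $h_i$, so that \eqref{eq:embed} holds. Write $\bar H_Q=\frac1N\sum_{Q'}H_{Q'}$ and $\bar B_Q=\frac1N\sum_{Q'}B_{Q'}$. Since $\bar B_Q$ annihilates polynomials,
\begin{equation}\label{eq:rec}
M_Q=\theta(\bar H_Q+\bar B_Q),\qquad B_Q=\theta(\bar H_Q^\perp+\bar B_Q).
\end{equation}
Note that $\theta^J=\Oh(1)$, because $J=\Oh(L)$.

\emph{Step 1: the trace bound.}
Every cell other than the root satisfies $0\preceq H_Q\preceq2A_Q^{-1}$. For leaves, this follows from $F_{\tau_J}\preceq2D$. Otherwise it follows from $H_Q\preceq X_Q\preceq A_Q^{-1}$. Lemma~\ref{lem:detrend} therefore applies to $K=\bar H_Q^\perp$. Iterating \eqref{eq:rec} gives, for all cells other than the root,
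\[
\tr(B_Q\St)\le CJ\theta^JL^{24q+1}|Q|\le CL^{24q+2}|Q|.
\]
For a cell of level $0\le j<J$, equations \eqref{eq:split}, \eqref{eq:trace} and \eqref{eq:mass} yield
\[
\tr(\bar H_QA_Q)\le2e|Q|\Big(1+\frac{c_{\tau_j}(0)}{a(\tau_{j+1})}\Big)\le Cb^{2\nu}|Q|\le CL^{10q}|Q|.
\]
At the root, we have used $c_0(0)=1$ and $\tau_1=1$. As $A_Q\preceq\St|_Q$, we conclude that $\tr(M_QA_Q)\le\kappa|Q|$.

\emph{Step 2: the lower bound.}
Assume \eqref{eq:cut} for all cells that are not leaves. We show by induction from fine to coarse levels that $M_Q\succeq A_Q^{-1}$ and $X_Q\succeq(1-1/U)A_Q^{-1}$. If a child $Q'$ is not a leaf, then $X_{Q'}\preceq A_{Q'}^{-1}\preceq M_{Q'}$. Monotonicity of detrending gives
\[
(1-1/U)A_{Q'}^{-1}\preceq X_{Q'}=H_{Q'}+X_{Q'}^\perp\preceq H_{Q'}+B_{Q'}.
\]
For a leaf, $A_{Q'}^{-1}\preceq H_{Q'}$ holds directly. Thus
\[
M_Q\succeq\theta(1-1/U)(1-4/L)A_Q^{-1}\succeq A_Q^{-1}.
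\]
By Step 1 and Lemma~\ref{lem:sweep}, the sweep for $Q$ then succeeds with conditional probability at least $1-U^{-3}$. The total failure probability is at most $U^{-2}+CnL^4U^{-3}\le1/U$. At the root, $A_{\mathcal S}=\St$, which proves the matrix inequalities of both theorems.

\emph{Step 3: the factors.}
Let $\Phi_Q$ be a basis of the polynomials restricted to $Q$. It has $m_Q\le\min\{m,|Q|\}$ columns, and elimination finds it in $\Oh(m|Q|^2)$ operations. For $q=1$, it is the vector of ones, and no coordinates are needed. We have
\[
H_Q=X_Q\Phi_Q(\Phi_Q\T X_Q\Phi_Q)^{-1}\Phi_Q\T X_Q.
\]
So $m_Q$ products with $X_Q$ and a Cholesky decomposition of order $m_Q$ give a factor of $H_Q$ with $m_Q$ columns. For leaves, the factor is diagonal. We stop if a sweep or a decomposition is undefined, which happens only on the failure event of Step 2.

Concatenating the factors of the children gives $\bar H_Q=W_QW_Q\T$. The matrix $W_Q$ has at most $N|Q|$ columns and at most $Nm|Q|$ nonzero entries. Let $O_Q$ be an orthonormal basis of the range of $W_Q\T\Phi_Q$, computed in $\Oh(Nm|Q|^2)$ operations. By least squares, $W_Q(I-O_QO_Q\T)$ is a factor of $\bar H_Q^\perp$. This factor and its transpose can be applied in $\Oh(Nm|Q|)$ operations.

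By \eqref{eq:rec}, $\bar B_Q$ is a nonnegative combination of the matrices $\bar H_{Q''}^\perp$ over the distinct descendants $Q''$ of $Q$ that are not leaves. One pass down the levels gives the coefficients. We let $V_Q$ be the concatenation of $W_Q$ and the factors of these matrices, each with its weight. Put $\Delta(Q)=\sum_{s\in Q}\Delta(s)$. Then $V_Q$ has at most $N\Delta(Q)$ columns, and a product with $V_Q$ or $V_Q\T$ costs $\Oh(Nm\Delta(Q))$. With Lemma~\ref{lem:overlap}, this completes the proof of Theorem~\ref{thm:prec}.

\emph{Step 4: the total cost.}
We form $V_Q$ and $A_QV_Q$ explicitly by applying $V_Q\T$ to the columns of $I$ and of $A_Q$. This costs $\Oh(Nm|Q|\Delta(Q))$. The products $X_Q\Phi_Q$ cost $\Oh(m\kappa L|Q|^2)$, which dominates the remaining work for $Q$. Furthermore,
\[
\sum_Q|Q|\Delta(Q)\le n\sum_s\Delta(s)^2,\qquad\sum_Q|Q|^2\le n\sum_s\Delta(s).
\]
By Lemma~\ref{lem:overlap}, the expected total is
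\[
\Oh\big(n^2m(J^2N^3+\kappa LJN)\big)=\Oh(n^2mL^{24q+7}).
\]
Constructing the cells and identifying duplicates by sorting costs $\Ot(n)$ in expectation. Finally, a product with $X$ costs $\Oh(\kappa Ln^2)$ by Lemma~\ref{lem:sweep}.
\end{proof}

\section{Reduction to matrix-vector products}\label{app:mv}
Here $\nu\le1$, and the functions $h_i$ are the Gaussian projections of Section~\ref{sec:cells}.

\begin{lemma}\label{lem:sparse}
\textbf{A preconditioner made of differences.}
In $\Ot(nd)$ expected operations, one can construct a matrix $V$ with $\Ot(n)$ columns in expectation, each with at most two nonzero entries. With probability at least $1-2U^{-2}$, we have $VV\T\succeq\St^{-1}$, and $v\T\St v\le CL^{24}$ for every column $v$.
\end{lemma}
\begin{proof}
Assume \eqref{eq:embed} and \eqref{eq:cut}. In each cell $Q$ other than the root, choose a location $x_Q$ with the smallest nugget. Write $f_Q=f(x_Q)$, and set $f_{\mathcal S}=0$ at the root. For a cell of level $j\ge1$, put $\lambda_Q=\tau_j^{-\nu}+D_{x_Q}$. Equation \eqref{eq:trace} with $t=0$, together with $A_Q\succeq D_{x_Q}I$, gives $\mathbf 1\T A_Q^{-1}\mathbf 1\le C|Q|/\lambda_Q$.

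Let $\mathcal E_Q=(f-f_Q\mathbf 1)\T A_Q^{-1}(f-f_Q\mathbf 1)$. By \eqref{eq:cut} and $\|x+y\|^2\le(1+1/L)\|x\|^2+(1+L)\|y\|^2$,
\[
\mathcal E_Q\le\frac\theta N\sum_{Q'}\Big\{(1+1/L)\,\mathcal E_{Q'}+CL\,\frac{|Q'|}{\lambda_{Q'}}(f_{Q'}-f_Q)^2\Big\}.
\]
For leaves, $\mathcal E_Q\le\sum_{s\in Q}(f(s)-f_Q)^2/D_s$. Iterate from the root. At most $N^j$ paths lead to a given cell of level $j$, since a path is determined by its grids. Each cell therefore receives a total weight of at most $\{\theta(1+1/L)\}^J=\Oh(1)$. This yields
\[
f\T\St^{-1}f\le CL\sum_{Q\text{ not a leaf}}\sum_{Q'}|Q'|\,\frac{(f_{Q'}-f_Q)^2}{\lambda_{Q'}}
+C\sum_{Q\text{ leaf}}\sum_{s\in Q}\frac{(f(s)-f_Q)^2}{D_s}.
\]
Write the right-hand side as $\|V\T f\|^2$, using $|Q'|$ identical columns for each term of the first sum. There are at most $(N+1)\sum_s\Delta(s)$ columns, so Lemma~\ref{lem:overlap} bounds their number and the cost.

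For $s,s'$ in a cell of level $j\ge1$, we have $\operatorname{Var}(Y(s)-Y(s'))\le D_s+D_{s'}+2(1-c(R_j))$. For $\tau=\tau_{\min\{j+1,J\}}$, equations \eqref{eq:moment} and \eqref{eq:ratio} give
\[
1-c(R_j)\le R_j^2\tau\int\min\{1,t/\tau\}\,\mu(dt)\le CL^{23}\tau^{-\nu}.
\]
Now $D_{x_Q}\le D_s$ for $s\in Q$, and $\tau_J^{-\nu}\le D_s$. Hence these columns satisfy $v\T\St v\le CL^{24}$. For a child of the root, $\operatorname{Var}Y(x_{Q'})=\lambda_{Q'}$, so the bound holds as well.
\end{proof}

The remaining argument is a recursion by subsampling, in the manner of \citet{dmy} and \citet{ds}. We give a variant that uses only principal submatrices.

\begin{proof}[Proof of Theorem~\ref{thm:mv}]
Consider a pair $(A,V)$ with $A\succ0$, $VV\T\succeq A^{-1}$, and $v\T Av\le\kappa_0=CL^{24}$ for all columns. Suppose that $V$ has $n_0\le U^3$ columns. Lemma~\ref{lem:sparse} and Markov's inequality provide such a pair with $A=\St$, except with probability $\Ot(U^{-2})$. Put $\delta=U^{-4}$. We construct a symmetric $X$ with $(1-\delta)A^{-1}\preceq X\preceq A^{-1}$.

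\emph{Step 1: subsampling.}
Let $\gamma=100\kappa_0L$ and $p=1/(C_1\gamma L^2)$, where $C_1$ is a large constant. Keep each column independently with probability $p$, obtaining $V_1$. Define
\[
\Lambda=A^{1/2}VV\T A^{1/2}\succeq I,\qquad\Lambda_1=A^{1/2}V_1V_1\T A^{1/2}.
\]
With probability at least $1-U^{-9}$,
\begin{equation}\label{eq:sample}
p\Lambda+\gamma I\preceq2(\Lambda_1+\gamma I).
\end{equation}
To see this, conjugate by $(p\Lambda+\gamma I)^{-1/2}$ and split the deterministic term $\gamma I$ into $\lceil100L\rceil$ equal parts. All summands then have norm at most $1/(100L)$, and their expectations sum to $I$. Apply \eqref{eq:chernoff} after rescaling, with deviation $1/2$.

Let $A_1=I+V_1\T AV_1/\gamma$. Its diagonal entries are at most $2$, so $(A_1,I)$ is again a pair of the required kind. Recursively, obtain $X_1$ with $(1-\delta)A_1^{-1}\preceq X_1\preceq A_1^{-1}$. Set $T=V_1X_1V_1\T/\gamma$, or $T=0$ if no column was kept.

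\emph{Step 2: the balancing preconditioner.}
Define
\[
P=T+\frac p\gamma\,(I-TA)VV\T(I-AT),\qquad R=I-A^{1/2}TA^{1/2}.
\]
If $X_1$ were exact, $R$ would equal $R_0=\gamma(\Lambda_1+\gamma I)^{-1}$. Since $R_0\succeq I/(n_0+1)\succeq\delta I$, we have
\[
R_0\preceq R\preceq R_0+\delta I\preceq2R_0,\qquad R\preceq I.
\]
By \eqref{eq:sample}, $(p/\gamma)\Lambda\preceq2R_0^{-1}\preceq4R^{-1}$. Moreover, $A^{1/2}PA^{1/2}=I-R+(p/\gamma)R\Lambda R$. Therefore
\[
\frac{3p}{4\gamma}I\preceq\frac p\gamma(I-R+R^2)\preceq A^{1/2}PA^{1/2}\preceq I+3R\preceq4I.
\]
Chebyshev approximation gives a polynomial $\pi$ of degree less than $k=\Oh(L\sqrt{\gamma/p})$ with $1-\delta\le x\pi(x)\le1$ on $[3p/(4\gamma),4]$. The operator $X=\pi(PA)P$ has the required property.

\emph{Step 3: the cost.}
A product with $X$ uses at most $2k$ products with $X_1$ and $\Oh(k)$ products with $A$, $V$ and $V\T$. We have $2kp\le CL\sqrt{\gamma p}\le1/2$ when $C_1$ is large.

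At depth $i\ge1$, the matrix is a linear combination of $I$ and a principal submatrix of $V\T\St V$. Its order $n_i$ has expectation $p^in_0$. As the columns of $V$ have at most two nonzero entries, a product with this matrix needs one product with a principal submatrix of $\St$ of order at most $2n_i$, and $\Oh(n_i)$ other operations. There are $\Oh(k(2k)^i)$ such products. The expected sum of the orders, and the expected remaining work, are thus
\[
\Oh\Big(kn+kn_0\sum_{i\ge0}(2kp)^i\Big)=\Ot(n+n_0).
\]
The depth exceeds $6L$ with probability $\Oh(U^{-3})$. A union bound over the depths makes the total failure probability at most $1/U$.
\end{proof}

\section{Proofs of the propositions}\label{app:inf}
\begin{proof}[Proof of Proposition~\ref{prop:inf}]
For $\lambda>0$,
\[
\lambda^{-1/2}=\frac1\pi\int_{\mathbb R}\frac{e^{x/2}}{\lambda+e^x}\,dx,\qquad
\log\lambda=\int_{\mathbb R}\Big(\frac{e^x}{1+e^x}-\frac{e^x}{\lambda+e^x}\Big)dx.
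\]
For $\lambda\in[U^{-1},2U]$, both integrands are analytic in $|\operatorname{Im}x|<\pi/2$ and bounded there by $CU^2e^{-|\operatorname{Re}x|/2}$. The trapezoidal rule with step $h$ therefore has error $\Oh(U^2e^{-\pi^2/h})$ \citep[Theorem~5.1]{trefethen}. Taking $h=1/(CL)$ and truncating at $|x|\le CL$ leaves $\Oh(L^2)$ nodes and makes the error any fixed negative power of $U$. Thus $\St^{\pm1/2}z$ and $\log(\St)z$ require $\Oh(L^2)$ solves with matrices $\Sigma+(D+e^xI)$.

Let $z\sim\mathcal N(0,I)$. Then $\St^{1/2}z$ proves (a).

The statistic $z\T\log(\St)z$ has mean $\log\det\St$ and variance at most $2n\log^2(2U)$. Averaging $\Oh(L^2\eta^{-2})$ copies proves (b).

With $x=\St^{-1/2}z$, the statistics $\frac12x\T(\partial_i\St)x$ have means $\frac12\tr(\St^{-1}\partial_i\St)$. Their covariances are $\frac12\tr(\St^{-1}\partial_i\St\,\St^{-1}\partial_l\St)$, which are the entries of the Fisher information. The other term of the gradient needs only $\St^{-1}y$. Averaging $\lceil\eta^{-2}\rceil$ copies proves (c).

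For (d), use (a) to draw the responses jointly at the observed and the prediction locations. Subtract from each simulated response at a prediction location its kriging predictor, at the cost of one solve per draw. The mean square of $\ell$ independent residuals is the predictive variance times $\chi^2_\ell/\ell$. A chi-squared tail bound and a union bound show that $\ell=\Oh(L\eta^{-2})$ suffices.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Let $\beta=\min\{1,(\nu-1)/2\}$. Then $\int t^{1+\beta}\mu(dt)<\infty$. From $|e^{-x}-1+x|\le x^{1+\beta}$ for $x\ge0$, we get
\[
c(r)=1-\mu_1r^2+\Oh(r^{2+2\beta}),\qquad\mu_1=\int t\,\mu(dt)>0.
\]
The matrix $B$ is the Gram matrix of some vectors $x_1,\dots,x_n$ of norm at most one. Take $\lambda=U^{-2/\beta}$, the $2n$ locations $\pm\lambda x_i$, and $D=\lambda^4I$. Their distances follow from $\|x_i\pm x_l\|^2=B_{ii}+B_{ll}\pm2B_{il}$ in $\Oh(n^2)$ operations, without computing the vectors $x_i$.

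The covariance matrix maps $(y,-y)$ to $(Ky,-Ky)$, where
\[
K=\lambda^4I+\big[c(\lambda\|x_i-x_l\|)-c(\lambda\|x_i+x_l\|)\big]_{i,l}.
\]
The expansion of $c$ gives $\|K/(4\mu_1\lambda^2)-B\|\le Cn\lambda^{2\beta}\le CU^{-3}$. Hence $4\mu_1\lambda^2K^{-1}$ approximates $B^{-1}$ with relative error $\Oh(U^{-2})$. Apply the assumed solver to $(y,-y)$, with $U$ replaced by $\lambda^{-4}$, and take half the difference of the two blocks of the output. After multiplication by $4\mu_1\lambda^2$, this is the required approximation of $B^{-1}y$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem[Ambikasaran et~al.(2016)]{ambikasaran} S.~Ambikasaran, D.~Foreman-Mackey, L.~Greengard, D.~W. Hogg, and M.~O'Neil. Fast direct methods for Gaussian processes. \emph{IEEE Trans. Pattern Anal. Mach. Intell.}, 38, 2016.
\bibitem[Angleitner et~al.(2021)]{angleitner} N.~Angleitner, M.~Faustmann, and J.~M. Melenk. $\mathcal H$-inverses for RBF interpolation. arXiv:2109.05763, 2021.
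\bibitem[Avron et~al.(2017)]{avron} H.~Avron, K.~L. Clarkson, and D.~P. Woodruff. Faster kernel ridge regression using sketching and preconditioning. \emph{SIAM J. Matrix Anal. Appl.}, 38, 2017.
\bibitem[Choi(1974)]{choi} M.-D. Choi. A Schwarz inequality for positive linear maps on $C^*$-algebras. \emph{Illinois J. Math.}, 18, 1974.
\bibitem[Combes and Thomas(1973)]{combes} J.~M. Combes and L.~Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. \emph{Comm. Math. Phys.}, 34, 1973.
\bibitem[Derezi\'nski et~al.(2024)]{dmy} M.~Derezi\'nski, C.~Musco, and J.~Yang. Faster linear systems and matrix norm approximation via multi-level sketched preconditioning. arXiv:2405.05865, 2024.
\bibitem[Derezi\'nski and Sidford(2025)]{ds} M.~Derezi\'nski and A.~Sidford. Approaching optimality for solving dense linear systems with low-rank structure. arXiv:2507.11724, 2025.
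\bibitem[Fefferman and Klartag(2009)]{fefferman} C.~Fefferman and B.~Klartag. Fitting a $C^m$-smooth function to data I. \emph{Ann. of Math.}, 169, 2009.
\bibitem[Gardner et~al.(2018)]{gardner} J.~Gardner, G.~Pleiss, D.~Bindel, K.~Q. Weinberger, and A.~G. Wilson. GPyTorch: blackbox matrix-matrix Gaussian process inference with GPU acceleration. \emph{NeurIPS}, 2018.
\bibitem[Griebel and Oswald(2012)]{griebel} M.~Griebel and P.~Oswald. Greedy and randomized versions of the multiplicative Schwarz method. \emph{Linear Algebra Appl.}, 437, 2012.
\bibitem[Gyger et~al.(2024)]{gyger} T.~Gyger, R.~Furrer, and F.~Sigrist. Iterative methods for full-scale Gaussian process approximations for large spatial data. arXiv:2405.14492, 2024.
\bibitem[Hochbaum and Maass(1985)]{hochbaum} D.~S. Hochbaum and W.~Maass. Approximation schemes for covering and packing problems in image processing and VLSI. \emph{J. ACM}, 32, 1985.
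\bibitem[Kaminetz and Webber(2026)]{kaminetz} E.~Kaminetz and R.~J. Webber. Everything is Vecchia: unifying low-rank and sparse inverse Cholesky approximations. arXiv:2603.05709, 2026.
\bibitem[Katzfuss(2017)]{katzfuss} M.~Katzfuss. A multi-resolution approximation for massive spatial datasets. \emph{J. Amer. Statist. Assoc.}, 112, 2017.
\bibitem[Leventhal and Lewis(2010)]{leventhal} D.~Leventhal and A.~S. Lewis. Randomized methods for linear constraints: convergence rates and conditioning. \emph{Math. Oper. Res.}, 35, 2010.
\bibitem[Mandel(1993)]{mandel} J.~Mandel. Balancing domain decomposition. \emph{Comm. Numer. Methods Engrg.}, 9, 1993.
\bibitem[Matou\v{s}ek(2002)]{matousek} J.~Matou\v{s}ek. \emph{Lectures on Discrete Geometry}. Springer, 2002.
\bibitem[OpenAI(2026)]{openai} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, github.com/openai/math, 2026.
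\bibitem[Sang and Huang(2012)]{sang} H.~Sang and J.~Z. Huang. A full scale approximation of covariance functions for large spatial data sets. \emph{J. R. Stat. Soc. B}, 74, 2012.
\bibitem[Sch\"afer et~al.(2021a)]{sso} F.~Sch\"afer, T.~J. Sullivan, and H.~Owhadi. Compression, inversion, and approximate PCA of dense kernel matrices at near-linear computational complexity. \emph{Multiscale Model. Simul.}, 19, 2021.
\bibitem[Sch\"afer et~al.(2021b)]{sko} F.~Sch\"afer, M.~Katzfuss, and H.~Owhadi. Sparse Cholesky factorization by Kullback--Leibler minimization. \emph{SIAM J. Sci. Comput.}, 43, 2021.
\bibitem[Stein et~al.(2013)]{stein} M.~L. Stein, J.~Chen, and M.~Anitescu. Stochastic approximation of score functions for Gaussian processes. \emph{Ann. Appl. Stat.}, 7, 2013.
\bibitem[Trefethen and Weideman(2014)]{trefethen} L.~N. Trefethen and J.~A.~C. Weideman. The exponentially convergent trapezoidal rule. \emph{SIAM Rev.}, 56, 2014.
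\bibitem[Tropp(2012)]{tropp} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 12, 2012.
\bibitem[Vyb\'iral(2020)]{vybiral} J.~Vyb\'iral. A variant of Schur's product theorem and its applications. \emph{Adv. Math.}, 368, 2020.
\end{thebibliography}
\end{document}
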